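\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\UZ}{\underline{\mathbb{Z}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\title{Orbit Spaces of $p$-adic Actions on Compacta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
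We determine the possible dimensions of the orbit space of an action of the $p$-adic integers on an $n$-dimensional compact metric space. For $n\geq 1$ they are $n$, $n+1$, $n+2$, $n+3$ and $\infty$, and for free actions only $n+3$ is excluded. Thus Yang's bound of 1960 is sharp, and a $p$-adic action can raise dimension to infinity. The latter happens already for a free action on the Menger curve. The tools are the homological algebra of $\UZ$-modules for cyclic $p$-groups and equivariant $K$-theory.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In his work \cite{Yang} on the Hilbert--Smith problem, Yang studied how an action of the $p$-adic integers $\ZZ_p$ changes dimension. Passing to the orbit space of a finite group never changes the dimension of a compactum, that is, of a compact metrizable space. For $\ZZ_p$ the dimension can go up, and Yang bounded the increase in the integral cohomological dimension $\dim_\ZZ$.

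\begin{thm}[\cite{Yang}, see also \cite{BRW}]
If $\ZZ_p$ acts on a compactum $X$ of dimension $n$, then $\dim_\ZZ X/\ZZ_p\leq n+3$.
\end{thm}

Cohomological dimension equals covering dimension when the latter is finite. So $\dim X/\ZZ_p$ is at most $n+3$ or is infinite. Examples in which dimension rises by one go back to Kolmogorov \cite{Kol}, and Raymond and Williams obtained a rise of two.

\begin{thm}[\cite{RW}]
For $n\geq 2$ there is an action of $\ZZ_p$ on an $n$-dimensional compactum whose orbit space has dimension $n+2$.
\end{thm}

This leaves two questions: whether the orbit space can be infinite dimensional, and whether it can have dimension $n+3$. To our knowledge both have remained open. The closest results on the first question concern other groups. Dranishnikov and West \cite{DW} raised dimension to infinity with an infinite product of groups of order $p$. Levin \cite{Levin1} showed that every compactum of rational cohomological dimension one is the orbit space of a free action of some Cantor group on a one-dimensional compactum. For $\ZZ_p$ itself, he studied in \cite{Levin2} which compacta are orbit spaces of free actions on compacta of smaller dimension.

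We answer both questions affirmatively, for every prime and in the lowest possible dimension.

\begin{customthm}{\ref{thm-menger}}
There is a free action of $\ZZ_p$ on the Menger curve whose orbit space is infinite dimensional.
\end{customthm}

\begin{customthm}{\ref{thm-all}}
Let $n\geq 1$. As $X$ ranges over $n$-dimensional compacta with an action of $\ZZ_p$, the values taken by $\dim X/\ZZ_p$ are exactly
\[
n,\quad n+1,\quad n+2,\quad n+3,\quad \infty.
\]
For free actions they are exactly $n$, $n+1$, $n+2$ and $\infty$.
\end{customthm}

Our starting point is Zeng's study \cite{Zeng} of modules over the constant Mackey functor $\UZ$ for cyclic $p$-groups. These modules have global dimension $3$, by a theorem of Arnold (see \cite{BSW}). Zeng's computations rest on one resolution of length $3$, which comes from the cells of a two-dimensional representation sphere and has the same shape for all cyclic $p$-groups. He combines it with pullback from quotient groups, and moves between this algebra and the homology of representation spheres.

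We use these ideas for all the quotients of $\ZZ_p$ at once. In the limit the resolution becomes a resolution of the constant sheaf on an orbit space, and its length is the $3$ in Yang's theorem. The same resolution gives the homology theories with which we show that the bounds are attained.

The actions are inverse limits of finite complexes. At each stage we replace a simplex by a large power of its $1$-skeleton, on which $\ZZ_p$ permutes the factors. This makes the limit one-dimensional, and the problem is to keep a map from the orbit space to a sphere essential. A power of a graph splits stably into induced representation spheres, and we treat these according to their stabilizers. A summand with small stabilizer is controlled by the transfer. A summand with large stabilizer is invisible to homology in a range of degrees, which accounts for $n+3$. In mod $p$ equivariant $K$-theory it is controlled in all degrees by an Euler class, which accounts for $\infty$.

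Replacing simplices by more complicated blocks is a classical method; see \cite{Kol,RW,Williams}. The use of mod $p$ $K$-theory to detect infinite dimension is due to Dranishnikov \cite{Dran}, and it was applied to group actions in \cite{DW}. What makes it work for $\ZZ_p$ is that the augmentation ideal of the representation ring is idempotent modulo $p$. Our way of using this is borrowed from almost ring theory \cite{GR}.

The paper is organized as follows. Section \ref{sec-alg} recalls the resolution and derives the upper bounds. Section \ref{sec-theories} sets up the homology and cohomology theories, and Section \ref{sec-powers} computes them on powers of a graph. In Section \ref{sec-actions} we construct the actions and prove the two theorems.

\section{$\UZ$-Modules and the $p$-adic Integers}\label{sec-alg}

Throughout, $G=\ZZ_p$ and $G_j=p^jG$, and $\gamma$ is a topological generator of $G$. The $G_j$ are the open subgroups of $G$, so any two open subgroups are comparable. We put $A=\ZZ[1/p]/\ZZ$.

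\subsection{The resolution}
For $C=G/G_k$, the fixed point Mackey functors of permutation modules are projective $\UZ$-modules. The resolution used in \cite[Section~3.3]{Zeng} is
\begin{equation}\label{eq-res}
0\to\UZ\xrightarrow{\Delta}\underline{\ZZ[C]}\xrightarrow{1-\gamma}\underline{\ZZ[C]}\xrightarrow{\nabla}\UZ\to\underline{\mathbb{B}}\to 0,
\end{equation}
where $\underline{\mathbb{B}}(C/L)=\ZZ/|L|$. The image of $\nabla$ is the dual $\UZ^*$ of $\UZ$. We need two consequences that do not depend on $k$.

For a $G$-module $M$, write $M^H$ and $M_H$ for the invariants and coinvariants of a subgroup $H$. If $M$ is a permutation module with finite orbits, then $M^G$ and $M_G$ are its values under the coefficient systems $\UZ$ and $\UZ^*$. The part of \eqref{eq-res} that resolves $\UZ^*$ is the natural exact sequence
\begin{equation}\label{eq-four}
0\to M^G\to M\xrightarrow{1-\gamma}M\to M_G\to 0.
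\end{equation}
The second consequence comes from dividing the fourth term of \eqref{eq-res} by $p^k$ and letting $k$ grow.

\begin{lem}\label{lem-orbit}
Let $O$ be an orbit of $G$ and let $C(O)$ be the group of locally constant functions $O\to\ZZ$. Then
\[
0\to\ZZ\to C(O)\xrightarrow{1-\gamma}C(O)\xrightarrow{\int}\ZZ[1/p]
\]
is exact, where $\int$ is the average. The image of $\int$ is $p^{-j}\ZZ$ if $O=G/G_j$, and it is $\ZZ[1/p]$ if $O=G$.
\end{lem}

\begin{proof}
For $O=G/G_j$ this is \eqref{eq-four} with $M=C(O)$. For $O=G$, take the colimit over $j$.
\end{proof}

\subsection{Upper bounds}
We use the following standard facts about compacta \cite{Eng,Bredon}.
\begin{itemize}
\item[(D1)] If $\dim Y\leq n$, then $H^i_c(U;\mathcal{S})=0$ for all $i>n$, all open $U\subset Y$ and all sheaves $\mathcal{S}$. If $\dim Y<\infty$, then $\dim Y$ equals $\dim_\ZZ Y$, the largest $i$ for which some $H^i_c(U;\ZZ)$ is nonzero.
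\item[(D2)] A map with zero-dimensional fibres does not lower dimension. The orbit map of a finite group preserves dimension.
\item[(D3)] $\dim(Y\times[0,1])=\dim Y+1$.
\item[(D4)] If for every $\varepsilon>0$ there is a map from $Y$ to a polyhedron of dimension at most $d$ with fibres of diameter less than $\varepsilon$, then $\dim Y\leq d$.
\item[(D5)] If $\dim Y<d$, then every map $Y\to S^d$ is nullhomotopic.
\end{itemize}

The next result is not new. We include a proof because it shows how \eqref{eq-res} enters.

\begin{prop}\label{prop-yang}
Let $G$ act on a compactum $X$ of dimension $n$, and let $Y=X/G$. Then $\dim_\ZZ Y\leq n+3$. If the action is free, then $\dim_\ZZ Y\leq n+2$.
\end{prop}

\begin{proof}
Let $\pi:X\to Y$ be the orbit map and $\cF=\pi_*\ZZ$. The stalk of $\cF$ at an orbit $O$ is $C(O)$. A locally constant function on a compact invariant set is fixed by some $G_j$, so averaging defines a map of sheaves $\cF\to\ZZ[1/p]$. By Lemma \ref{lem-orbit} there is an exact sequence of sheaves on $Y$
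\[
0\to\ZZ\to\cF\xrightarrow{1-\gamma}\cF\to\ZZ[1/p]\to\cT\to 0,
\]
and $\cT=0$ if the action is free. It suffices to show that $H^i_c(U;-)$ vanishes on $\cF$, $\ZZ[1/p]$ and $\cT$ for $i>n$.

The fibres of $\pi$ are zero-dimensional, so $H^i_c(U;\cF)=H^i_c(\pi^{-1}U;\ZZ)=0$. Averaging makes $\ZZ[1/p]$ a retract of $\pi_*\ZZ[1/p]$, to which the same argument applies. Finally, $\cT$ is the union of the images of the constant sheaves $p^{-j}\ZZ$. The $j$-th image is supported on the closed set $X^{G_j}/G$, which has dimension at most $n$ by (D2). Since $H_c^i$ commutes with filtered colimits, we are done.
\end{proof}

\section{Equivariant Homology and $K$-Theory}\label{sec-theories}

Let $H\subset G$ be an open subgroup. An \textbf{$H$-complex} is a finite $H/G_k$-CW-complex for some $k$. The theories below are reduced theories on pointed complexes, and we apply them to an unpointed complex by adding a disjoint base point.

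\subsection{Three homology theories}
For a pointed $H$-complex $Z$, let $C(Z)$ be its singular chain complex relative to the base point. This is a complex of permutation modules with finite orbits.

\begin{defi}
The \textbf{orbit homology} and the \textbf{invariant homology} of $Z$ are
\[
\cA^H_i(Z)=H_i(C(Z)_H\otimes A)=\widetilde H_i(Z/H;A),\qquad \cI^H_i(Z)=H_i(C(Z)^H).
\]
For $H=G$ we omit the superscript, and we let $\cB_i(Z)$ be the homology of the total complex of
\[
C(Z)\xrightarrow{1-\gamma}C(Z)\to C(Z)_G[1/p],
\]
with the three terms placed in degrees $2$, $1$ and $0$.
\end{defi}

The first two are Bredon homology with coefficients $\UZ^*\otimes A$ and $\UZ$. All three are equivariant homology theories that vanish in negative degrees. We have $\cA_*(G_+\wedge_HZ)=\cA^H_*(Z)$, and likewise for $\cI$.

For open subgroups $L\subset H$, summing over cosets defines the \textbf{transfer}
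\[
\tr:\cA^H_*(Z)\to\cA^L_*(Z).
\]
It is natural in $Z$ and transitive in the subgroups. If $H$ acts trivially on $Z$, it is multiplication by $[H:L]$.

The theory $\cB$ is the one suited to free actions, because of part (3) of the next lemma.

\begin{lem}\label{lem-B}
Let $Z$ be a pointed $G$-complex.
\begin{enumerate}
\item There is a natural exact sequence $\cI_{i-2}(Z)\to\cB_i(Z)\to\cA_i(Z)$.
\item If $G$ acts trivially, then $\cB_i(Z)\to\cA_i(Z)$ is onto.
\item If $\widetilde H_i(Z;\ZZ)=0$ for $i\leq d$, then $\cB_i(Z)=0$ for $i\leq d$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $C=C(Z)$. The complex defining $\cB$ maps onto $C_G[1/p]/C_G=C_G\otimes A$. The kernel is the total complex of $C\to C\to C_G$, which by \eqref{eq-four} is quasi-isomorphic to $\Sigma^2C^G$. This proves (1).

For a trivial action $1-\gamma=0$. The complex defining $\cB$ is then the sum of $\Sigma^2C$ and the cone of $C\to C[1/p]$, which gives (2).

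For (3), note that $G$ acts through a finite $p$-group, so $C_G[1/p]$ is a retract of $C[1/p]$. Hence none of the three terms has homology in degrees at most $d$.
\end{proof}

\subsection{$K$-theory modulo $p$}
Let $M_p=S^1\cup_pe^2$, with trivial action. For a pointed $H$-complex $Z$, put
\[
h^*_H(Z)=\colim_k\widetilde K^*_{H/G_k}(Z\wedge M_p),
\]
where $K$ is complex equivariant $K$-theory \cite{Segal} and the colimit is along inflation. This is a cohomology theory, and it is annihilated by $p^2$. It is a module over the ring $R(H)$ spanned by the continuous characters of $H$, and hence over $R=R(G)$. It inherits the following from the finite quotients.
\begin{itemize}
\item There are induction isomorphisms $h^*_G(G_+\wedge_HZ)=h^*_H(Z)$.
\item For open $L\subset H$ there are natural $R(H)$-linear transfers $\tr:h^*_L(Z)\to h^*_H(Z)$.
\item If $W$ is a sum of characters $\psi$, there is a Thom isomorphism $h^*_H(Z\wedge S^W)\cong h^*_H(Z)$. Under it, the inclusion $S^0\to S^W$ induces multiplication by the Euler class $\prod(1-\psi)$.
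\end{itemize}

Let $\chi_l(x)=\exp(2\pi ix/p^l)$, a character of $G$ with kernel $G_l$, and let $e_l=1-\chi_l\in R$. Expanding $\chi_l=(1-e_{l+2})^{p^2}$, and using $\chi_l^{p^l}=1$, we get
\begin{equation}\label{eq-e}
e_l\in(p^2,e_{l+2}^2),\qquad e_l^{p^l}\in pR.
\end{equation}

\begin{lem}\label{lem-faithful}
If $\xi\in h^*_G(Z)$ is nonzero, then $e_l\xi\neq 0$ for all large $l$.
\end{lem}

\begin{proof}
Choose $k$ such that $G_k$ acts trivially on $Z$. An equivariant vector bundle splits canonically according to the characters of $G_k$, so $h^*_G(Z)$ is a direct sum indexed by these characters. The support of $\xi$ is a nonempty finite set of characters. Multiplication by $\chi_l$ translates it by $\chi_l|_{G_k}$, which has order $p^{l-k}$ for $l\geq k$. Once $p^{l-k}$ exceeds the size of the support, we have $\chi_l\xi\neq\xi$.
\end{proof}

\begin{lem}\label{lem-euler}
Let $L=G_s$ with $s\leq l$, and let $V$ be a real representation of $L$ that contains $\RR[L/G_{l+9}]$. Then the inclusion $S^{V^{G_l}}\to S^V$ induces zero on $h^*_L$.
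\end{lem}

\begin{proof}
Put $U=l-s+9$, and consider the characters of $L$ of order $p^u$ with $U-7\leq u\leq U$. They are trivial on $G_{l+9}$ and nontrivial on $G_l$. None is real, because $u\geq 2$. Choose one from each conjugate pair, and let $W$ be the sum of the chosen characters. Then $V=V_1\oplus W$ with $V^{G_l}\subset V_1$, so the inclusion factors through $S^{V_1}\to S^{V_1}\wedge S^W$. It is enough to show that the Euler class of $W$ lies in $p^2R(L)$.

Let $\theta$ be a character of order $p^U$ and $x=1-\theta$. Then $x^{p^U}\equiv 0$ modulo $p$. If $\psi$ has order $p^u$, then $1-\psi$ is divisible by $1-\theta^{p^{U-u}}$, which is congruent to $x^{p^{U-u}}$ modulo $p$. We chose $(p^u-p^{u-1})/2\geq p^u/4$ characters of order $p^u$. Hence the factors coming from any four values of $u$ have product in $pR(L)$. There are eight values of $u$.
\end{proof}

\begin{defi}
An inverse sequence $(N_j)$ of $R/p^2$-modules is \textbf{negligible} if for all $j$ and $l$ there is $j'\geq j$ such that $e_l$ annihilates the image of $N_{j'}\to N_j$.
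\end{defi}

\begin{lem}\label{lem-serre}
Let $N'\to N\to N''$ be maps of inverse sequences of $R/p^2$-modules, exact at each $N_j$. If $N'$ and $N''$ are negligible, then so is $N$.
\end{lem}

\begin{proof}
Given $j$ and $l$, choose $j_1$ such that $e_{l+2}$ annihilates the image of $N'_{j_1}\to N'_j$. Then choose $j_2$ such that it annihilates the image of $N''_{j_2}\to N''_{j_1}$. If $x\in N_{j_2}$, the image of $e_{l+2}x$ in $N_{j_1}$ comes from $N'_{j_1}$. So $e_{l+2}^2x$ maps to zero in $N_j$. Now apply \eqref{eq-e}.
\end{proof}

\section{Powers of a Graph}\label{sec-powers}

Fix an open subgroup $H\subset G$ and a finite connected pointed graph $F$. Let
\[
Z_j=\Map(G/G_j,F),
\]
with $H$ permuting the coordinates and the constant map as base point. The projections $G/G_{j+1}\to G/G_j$ give inclusions $Z_j\subset Z_{j+1}$. This section has two aims: to show that the sequence $(Z_j)$ is eventually acyclic for orbit homology through degree $3$, and that it is negligible for $K$-theory.

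A pointed homotopy equivalence of graphs induces compatible $H$-equivalences of their powers. We may therefore assume that $F$ is a wedge of circles. We also discard the finitely many $j$ for which $G_j\not\subset H$.

\subsection{A splitting into representation spheres}
A cell $c$ of $Z_j$ other than the base point is given by a nonempty subset $J_c\subset G/G_j$ and a choice of one circle of $F$ for each element of $J_c$. Let $L_c\subset H$ be the setwise stabilizer of $c$, and let $V_c=\RR^{J_c}$. Then $L_c$ contains $G_j$, and $L_c/G_j$ acts freely on $J_c$. Thus $V_c$ is a nonzero multiple of $\RR[L_c/G_j]$.

Projecting to the coordinates in $J_c$, then to the chosen circles, and then to their smash product, we obtain an $L_c$-map
\[
\pi_c:Z_j\to S^{V_c}.
\]
The following is a form of the classical stable splitting of a product.

\begin{lem}\label{lem-split}
Let $c$ run over representatives of the $H$-orbits of these cells. The maps
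\[
(\pi_{c*}\tr)_c:\cA^H_*(Z_j)\to\bigoplus_c\cA^{L_c}_*(S^{V_c}),\qquad
\sum_c\tr\pi_c^*:\bigoplus_ch^*_{L_c}(S^{V_c})\to h^*_H(Z_j)
\]
are isomorphisms.
\end{lem}

\begin{proof}
Let $Z^m\subset Z_j$ consist of the points with at most $m$ coordinates away from the base point. Then
\[
Z^m/Z^{m-1}=\bigvee_{|J_c|=m}H_+\wedge_{L_c}S^{V_c}.
\]
For $|J_c|=m$, the map $\pi_c$ collapses $Z^{m-1}$, and on $Z^m/Z^{m-1}$ it is the projection to the wedge summand $S^{V_c}$. So on this quotient the maps indexed by the cells with $|J_c|=m$ give the induction isomorphisms.

Suppose inductively that the cells with $|J_c|<m$ give an isomorphism on $\cA^H_*(Z^{m-1})$. This isomorphism factors through $\cA^H_*(Z^m)$, so the long exact sequence of $(Z^m,Z^{m-1})$ breaks into short exact sequences. The five lemma gives the statement for $Z^m$. The argument for $h^*_H$ is dual.
\end{proof}

\subsection{Homology}

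\begin{lem}\label{lem-sphere}
Let $V$ be a real representation of a finite group $L$, with $V^L\neq 0$ and $\dim V\geq 4$. Then $\widetilde H_i(S^V/L;A)=0$ for $i\leq 3$.
\end{lem}

\begin{proof}
Write $V=V^L\oplus V'$ and $m=\dim V^L$. If $V'=0$ the claim is clear. Otherwise $S^V/L$ is the $(m+1)$-fold suspension of the nonempty complex $S(V')/L$, where $S(V')$ is the unit sphere. Since $m+1\geq 2$, its integral homology is torsion free in degrees at most $2$. Its reduced rational homology vanishes below degree $\dim V$, so $\widetilde H_i(S^V/L;\ZZ)$ is finite for $i\leq 3$. As $A$ is divisible, the universal coefficient theorem gives the claim.
\end{proof}

\begin{prop}\label{prop-homology}
We have $\colim_j\cA^H_i(Z_j)=0$ for $i\leq 3$, and $\cI^H_0(Z_j)=0$ for all $j$.
\end{prop}

\begin{proof}
Let $w\in\cA^H_i(Z_j)$ with $i\leq 3$, and choose $a$ with $p^aw=0$. Put $j'=j+a+1$. We show that each component of the image of $w$ in $\cA^H_i(Z_{j'})$, in the sense of Lemma \ref{lem-split}, is zero.

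Let $c$ be a cell of $Z_{j'}$. If $|J_c|\geq 4$, the component lies in a group that vanishes by Lemma \ref{lem-sphere}. If $|J_c|\leq 3$, then $L_c/G_{j'}$ has order at most $3$, so $L_c\subset G_{j'-1}=G_{j+a}$. By naturality, the component is an image of $\tr w\in\cA^{L_c}_i(Z_j)$. This transfer factors through the transfer from $G_j$ to $G_{j+a}$. The latter is multiplication by $p^a$, because $G_j$ acts trivially on $Z_j$. Hence $\tr w=0$.

For the second statement, every fixed set of $Z_j$ is a power of $F$ and so is connected. A point with stabilizer $L$ can be joined to the base point by an $L$-fixed path. The sum of the translates of this path over $H/L$ is an invariant chain, and its boundary is the orbit sum of the point.
\end{proof}

\begin{exam}
The range in Lemma \ref{lem-sphere} cannot be extended. Let $L$ be a cyclic $p$-group of order at least $4$ and $V=\RR[L]$. The sphere $S(V')$ is simply connected, and the elements of $L$ that fix a point of it form the subgroup of index $p$. So $S(V')/L$ has fundamental group $\ZZ/p$, and $H_3(S^V/L;\ZZ)=\ZZ/p$. This contributes to $H_4(S^V/L;A)$.
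\end{exam}

\subsection{$K$-theory}
In $K$-theory no restriction on the degree is needed.

\begin{prop}\label{prop-K}
The inverse sequence $(h^*_H(Z_j))$ is negligible.
\end{prop}

\begin{proof}
Since $e_{l+1}$ divides $e_l$, it is enough to treat $l\geq j$. We show that $e_l$ annihilates the image of $h^*_H(Z_{l+9})\to h^*_H(Z_j)$. By Lemma \ref{lem-split}, this image is generated by the elements
\[
\tr\big((\pi_c|_{Z_j})^*y\big),\qquad y\in h^*_{L_c}(S^{V_c}),
\]
where $c$ is a cell of $Z_{l+9}$.

If $L_c\subset G_l$, then $e_l$ restricts to zero on $L_c$. It therefore annihilates every transfer from $L_c$.

Otherwise $G_l\subset L_c$. The group $G_l$ acts trivially on $Z_j$, so $\pi_c$ maps $Z_j$ into the $G_l$-fixed points of $S^{V_c}$. Since $V_c$ contains $\RR[L_c/G_{l+9}]$, Lemma \ref{lem-euler} gives $(\pi_c|_{Z_j})^*y=0$.
\end{proof}

\section{Construction of the Actions}\label{sec-actions}

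We first describe a modification of a single $G$-complex, and then iterate it. A \textbf{$G$-polyhedron} is a finite simplicial complex on which $G$ acts simplicially through a finite quotient, so that the stabilizer of each simplex fixes it pointwise. Barycentric subdivisions and skeleta of $G$-polyhedra are $G$-polyhedra. So, after barycentric subdivision, is any finite complex of convex cells that such a quotient permutes by affine maps.

\subsection{The modification}
Let $P$ be a $G$-polyhedron. A simplex of its barycentric subdivision is a chain $\tau=[\sigma_0\subset\dots\subset\sigma_k]$ of simplices of $P$. We write $F_\tau$ for the $1$-skeleton of $\sigma_0$, a finite connected graph.

\begin{defi}
For $j\geq 0$, the \textbf{$j$-th modification} of $P$ is
\[
P[j]=\bigcup_\tau\ \tau\times\Map(G/G_j,F_\tau)\ \subset\ P\times\Map(G/G_j,P^{(1)}),
\]
with the action $g(x,\phi)=(gx,g\circ\phi\circ g^{-1})$. Let $q:P[j]\to P$ be the projection. Let $r:P[j]\to P^{(1)}$ send $(x,\phi)$ to the value of $\phi$ on the identity coset.
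\end{defi}

The space $P[j]$ is a union of products of simplices, so we may regard it as a $G$-polyhedron. There are inclusions $P[j]\subset P[j+1]$ over $P$. The map $q$ is equivariant. If $\tau'$ is a face of $\tau$, then $F_\tau\subset F_{\tau'}$. So the fibre of $q$ over an interior point of $\tau$ is $\Map(G/G_j,F_\tau)$, which is nonempty and connected. The map $r$ is not equivariant in general, but
\begin{equation}\label{eq-close}
q(z)\text{ and }r(z)\text{ lie in a common simplex of }P\text{ for every }z\in P[j].
\end{equation}

\begin{prop}\label{prop-lift}
Let $P$ be a $G$-polyhedron.
\begin{enumerate}
\item For $d\leq 4$, each class in $\cA_d(P)$ lifts to $\cA_d(P[j])$ for large $j$.
\item For $d\leq 3$, each class in $\cB_d(P)$ lifts to $\cB_d(P[j])$ for large $j$.
\item Each nonzero class in $h^*_G(P)$ has nonzero image in $h^*_G(P[j])$ for large $j$.
\end{enumerate}
\end{prop}

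\begin{proof}
Let $Q_j$ be the cofibre of $P[j]_+\to P_+$. Filter it by the parts lying over the skeleta of the barycentric subdivision of $P$. The filtration is finite and compatible with the inclusions $Q_j\subset Q_{j+1}$.

Let $\tau$ be a $k$-simplex of the subdivision, with stabilizer $H$. Then $H$ fixes $\tau$ and $F_\tau$ pointwise. Choose a vertex of $F_\tau$ as base point, and form $Z_j=\Map(G/G_j,F_\tau)$ as in Section \ref{sec-powers}. The orbit of $\tau$ contributes to the $k$-th filtration quotient the cofibre of
\[
G_+\wedge_H\Sigma^k(Z_j)_+\to G_+\wedge_HS^k.
\]
This is equivalent to $G_+\wedge_H\Sigma^{k+1}Z_j$, compatibly in $j$.

By Proposition \ref{prop-homology} and induction on the filtration,
\[
\colim_j\cA_i(Q_j)=0\quad(i\leq 4),\qquad \cI_i(Q_j)=0\quad(i\leq 1).
\]
Lemma \ref{lem-B}(1) then gives $\colim_j\cB_i(Q_j)=0$ for $i\leq 3$. The obstruction to lifting a class from $P$ to $P[j]$ is its image in the homology of $Q_j$, so (1) and (2) follow.

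By Proposition \ref{prop-K} and Lemma \ref{lem-serre}, the sequence $(h^*_G(Q_j))$ is negligible. Let $\xi\in h^*_G(P)$ be nonzero, and use Lemma \ref{lem-faithful} to choose $l$ with $e_l\xi\neq 0$. The kernel of $h^*_G(P)\to h^*_G(P[j])$ is the image of
\[
h^*_G(Q_j)\to h^*_G(Q_0)\to h^*_G(P).
\]
For large $j$ this image is annihilated by $e_l$, so it does not contain $\xi$.
\end{proof}

To make the limiting action free we use a second operation. Let $S_k$ be the unit sphere in the sum of $2p^k$ copies of $\chi_k$. It is a $G$-polyhedron, being a join of polygons. It has dimension at least $3$, and every point has stabilizer $G_k$.

\begin{lem}\label{lem-free}
For every $G$-complex $P$, the projection $P\times S_k\to P$ is surjective on $\cB_d$ for $d\leq 3$ and injective on $h^*_G$.
\end{lem}

\begin{proof}
The cofibre is $P_+\wedge S^W$, where $W$ is the sum of $2p^k$ copies of $\chi_k$. Its reduced homology vanishes in degrees at most $3$, so Lemma \ref{lem-B}(3) gives the first claim. By the Thom isomorphism, the kernel on $h^*_G$ is $e_k^{2p^k}h^*_G(P)$. This is zero, since $e_k^{2p^k}\in p^2R$ by \eqref{eq-e}.
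\end{proof}

\subsection{Inverse limits}
Fix $d\geq 1$. We build inverse sequences of $G$-polyhedra $X_i$, starting from $X_0=S^d$ with the trivial action. Each $X_i$ is given a metric $\rho_i$ of diameter at most $1$, and the limit has the metric $\sum_i2^{-i}\rho_i$.

\begin{defi}
Such a sequence is \textbf{thin} if the following hold for every $i$.
\begin{enumerate}
\item The image of each simplex of $X_i$ in each $X_l$, $l\leq i$, has diameter at most $2^{-i}$.
\item The bonding map is an equivariant composite $X_{i+1}\to X_i[j_i]\xrightarrow{q}X_i$ for some $j_i$.
\end{enumerate}
\end{defi}

Condition (1) can always be arranged by subdividing $X_i$ before choosing $j_i$. We do so without further mention.

\begin{prop}\label{prop-limit}
Let $(X_i)$ be a thin sequence in which no map $X_i/G\to S^d$ is nullhomotopic. Put $X=\lim X_i$ and $Y=X/G$. Then $\dim X=1$ and $\dim Y\geq d$. Moreover:
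\begin{enumerate}
\item If $\dim X_i\leq d$ for all $i$, then $\dim Y=d$.
\item If each $X_{i+1}$ maps equivariantly to $S_{i+1}$, then $G$ acts freely on $X$.
\end{enumerate}
\end{prop}

\begin{proof}
The space $X$ is a nonempty compactum with a continuous action of $G$. Since $G$ is compact, $Y=\lim X_i/G$. If $Y\to S^d$ were nullhomotopic, then so would be $X_i/G\to S^d$ for large $i$, because $S^d$ is a compact polyhedron. So $\dim Y\geq d$ by (D5).

Consider the composite
\[
X\to X_{i+1}\to X_i[j_i]\xrightarrow{r}X_i^{(1)}.
\]
If two points have the same image, then by \eqref{eq-close} their coordinates in $X_i$ lie in intersecting simplices. Their distance is therefore at most $5\cdot2^{-i}$. By (D4), $\dim X\leq 1$. If $X$ were zero-dimensional, then $Y$ would be too, because the orbit map is open and closed. Hence $\dim X=1$.

Part (1) follows from (D4), applied to the maps $Y\to X_i/G$. In (2), every stabilizer lies in $\bigcap_iG_i=0$.
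\end{proof}

\subsection{Finite-dimensional orbit spaces}

\begin{prop}\label{prop-finite}
For $1\leq d\leq 4$ there is an action of $G$ on a one-dimensional compactum whose orbit space has dimension $d$. For $d\leq 3$ the action can be chosen free.
\end{prop}

\begin{proof}
The theories $\cA$ and $\cB$ vanish in negative degrees. So a class of degree $d$ in either theory lifts to the $d$-skeleton of any $G$-polyhedron.

Let $d=4$, and choose a nonzero $w_0\in\cA_4(S^4)=A$. Suppose that $X_i$ and a lift $w_i\in\cA_4(X_i)$ of $w_0$ have been constructed. By Proposition \ref{prop-lift}(1), the class $w_i$ lifts to some $X_i[j_i]$. Let $X_{i+1}$ be the $4$-skeleton of $X_i[j_i]$, and let $w_{i+1}$ be a lift to it. Each map $X_i/G\to S^4$ is nonzero on $H_4(-;A)$, so it is not nullhomotopic. Proposition \ref{prop-limit} applies.

Let $d\leq 3$. By Lemma \ref{lem-B}(2) there is $w_0\in\cB_d(S^d)$ with nonzero image in $\cA_d(S^d)$. Given a lift $w_i\in\cB_d(X_i)$, lift it to some $X_i[j_i]$ by Proposition \ref{prop-lift}(2), and then to $X_i[j_i]\times S_{i+1}$ by Lemma \ref{lem-free}. Let $X_{i+1}$ be the $d$-skeleton of this product, and lift once more. The image of $w_i$ in $\cA_d(X_i)$ shows that $X_i/G\to S^d$ is not nullhomotopic. Both parts of Proposition \ref{prop-limit} apply.
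\end{proof}

\subsection{Infinite-dimensional orbit spaces}
We identify the Menger curve by the one-dimensional case of Bestvina's theorem \cite{Bestvina}. It states that a connected, locally connected, one-dimensional compactum is homeomorphic to the Menger curve if any two paths in it can be uniformly approximated by paths with disjoint images.

\begin{thm}\label{thm-menger}
There is a free action of $\ZZ_p$ on the Menger curve whose orbit space is infinite dimensional.
\end{thm}

\begin{proof}
Take $d=4$. The reduced theory of $S^4$ is $R\otimes\widetilde K^*(S^4\wedge M_p)$, which is nonzero. So there is a nonzero class $\xi\in h^*_G(X_0)$ that restricts to zero on a point.

Suppose that $\xi$ has nonzero image in $h^*_G(X_i)$. By Proposition \ref{prop-lift}(3), choose $j_i$ such that its image in $h^*_G(X_i[j_i])$ is nonzero, and put
\[
X_{i+1}=X_i[j_i]\times S_{i+1}.
\]
By Lemma \ref{lem-free}, the image of $\xi$ in $h^*_G(X_{i+1})$ is nonzero.

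If $X_i/G\to S^4$ were nullhomotopic, then $X_i\to S^4$ would be equivariantly nullhomotopic and would pull $\xi$ back to zero. So Proposition \ref{prop-limit} applies. It shows that $G$ acts freely on the one-dimensional compactum $X=\lim X_i$, and that $\dim X/G\geq 4$. On the other hand, $\dim_\ZZ X/G\leq 3$ by Proposition \ref{prop-yang}. By (D1), the orbit space is infinite dimensional.

It remains to identify $X$. The bonding maps are surjective with connected fibres, so the same is true of the projections $q_i:X\to X_i$. Hence the preimage under $q_i$ of a connected open set is connected. Such preimages form a basis of $X$, so $X$ is connected and locally connected. In particular, its connected open subsets are path connected.

Let $\alpha$ and $\beta$ be paths in $X$, and let $\varepsilon>0$. Choose $i\geq 1$ and $\delta>0$ such that $q_i^{-1}(B)$ has diameter less than $\varepsilon$ whenever $B$ has diameter less than $\delta$. The polyhedron $X_i$ has a sphere of dimension at least $3$ as a factor. By general position in that factor, $q_i\alpha$ and $q_i\beta$ can be approximated arbitrarily well by disjoint paths $\alpha'$ and $\beta'$.

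Divide $[0,1]$ into short intervals. Enclose the image of each interval under $\alpha'$ in a small connected open set, and do the same for $\beta'$, so that the two families have disjoint unions. The preimages of these sets in $X$ are path connected, and consecutive ones intersect. Concatenating paths in the preimages gives two disjoint paths in $X$. If the approximations are close enough and the open sets are small enough, their projections are $\delta$-close to $q_i\alpha$ and $q_i\beta$. The paths themselves are then $\varepsilon$-close to $\alpha$ and $\beta$. By Bestvina's theorem, $X$ is the Menger curve.
\end{proof}

\begin{thm}\label{thm-all}
Let $n\geq 1$. As $X$ ranges over $n$-dimensional compacta with an action of $\ZZ_p$, the values taken by $\dim X/\ZZ_p$ are exactly
\[
n,\quad n+1,\quad n+2,\quad n+3,\quad \infty.
\]
For free actions they are exactly $n$, $n+1$, $n+2$ and $\infty$.
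\end{thm}

\begin{proof}
No other value occurs, by (D1), (D2) and Proposition \ref{prop-yang}. For $n=1$, the listed values are realized by Proposition \ref{prop-finite} and Theorem \ref{thm-menger}. For larger $n$, multiply these examples by $[0,1]^{n-1}$ with the trivial action and apply (D3).
\end{proof}

\begin{rmk}
Let $\Gamma$ be a metrizable profinite group with a closed subgroup $G\cong\ZZ_p$, for example an infinite compact $p$-adic Lie group. The map $\Gamma\to\Gamma/G$ has a continuous section, so $\Gamma\times_GX$ is homeomorphic to $\Gamma/G\times X$. Taking $X$ as in Theorem \ref{thm-menger}, we see that $\Gamma$ also acts freely on a one-dimensional compactum with infinite-dimensional orbit space.
\end{rmk}

\end{document}
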